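\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Colored Graphs without Monochromatic or Colorful Trees]{Colored Graphs\\ without Monochromatic or Colorful Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A subgraph of an edge-colored complete graph is monochromatic if its edges all
have the same color, and colorful, or rainbow, if no two of them do. The
constrained Ramsey number $f(S,T)$ is the least $n$ such that every coloring of
$K_n$, with any number of colors, contains a monochromatic $S$ or a colorful
$T$. We show that $f(S,T)=O(st)$ for all trees $S$ and $T$ on $s$ and $t$
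vertices. This proves a conjecture made by Jamison, Jiang and Ling in 2003, and
is best possible up to the constant.

The proof uses only the fact that every color class is sparse. It therefore
also gives the order of $f(S,T)$ for certain complete bipartite graphs $S$. As
a further consequence, the Erd\H{o}s--Rado number of a tree of bounded degree
is quadratic in its number of vertices.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that the edges of a complete graph are colored from an unlimited
palette, in such a way that a given tree $S$ never occurs in a single color and
a given tree $T$ never occurs with all its edges colored differently. How many
vertices can the graph have? Jamison, Jiang and Ling \cite{JJL} conjectured
that the answer is $O(st)$, where $s$ and $t$ are the numbers of vertices of
the two trees. We prove their conjecture here (Theorem \ref{Thm:JJL}).

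Our plan resembles the analysis by Ball, Pultr and Vojt\v{e}chovsk\'y
\cite{BPV} of colorings without colorful cycles. When a short configuration
cannot be colorful, one of its edges is forced to repeat a nearby color, and
the forced repetitions organize the graph into cliques of a simple kind. For us
the configurations are paths with five edges. In Section \ref{Sec:Exc} we show
that either such paths are always available to join two pieces of a tree, or
else, in a large part of the graph, almost every edge repeats a color belonging
to one of its ends. The simple cliques that result are called lexical. They are
close relatives of the exact Gallai cliques of \cite{BPV}, and colorful trees
are easy to find in them.

The difficulty is that a small proportion of exceptional edges can prevent any
one lexical clique from being large. But an exceptional edge also offers a way
out of one lexical clique and into another, so that the vertices which do the
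most damage provide the most exits. Section \ref{Sec:Lex} balances these two
effects at all scales at once (Proposition \ref{Pr:Cliques}). The matching way
of cutting up a tree is described in Section \ref{Sec:Knots}, and the two are
fitted together in Section \ref{Sec:Trees}. Section \ref{Sec:Ramsey} contains
the consequences for Ramsey numbers.

It follows from the canonical Ramsey theorem of Erd\H{o}s and Rado \cite{ER}
that $f(S,T)$ is finite whenever $T$ is a forest. For trees, Jamison, Jiang and
Ling proved that order $st$ is necessary and that $O(st\,d)$ is sufficient,
where $d$ is the diameter of $T$; in general this is $O(st^2)$. Later work
concentrated on the case in which $T$ is a path. There Wagner \cite{Wagner}
obtained $O(s^2t)$, Loh and Sudakov \cite{LS} obtained $O(st\log t)$, and
Gishboliner, Milojevi\'c, Sudakov and Wigderson \cite{GMSW} replaced the
logarithm by any fixed function of the inverse Ackermann hierarchy. These are
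the best bounds known to us, and they leave the conjecture open even for paths.
We owe several ideas to these papers. Orienting the color classes, and
attaching colors to vertices so as to obtain a tournament, are devices of
\cite{Wagner, LS}. Gluing paths along the edges that violate this pattern is a
device of \cite{GMSW}. The distinction between trees with many leaves and trees
with many bare paths is standard; see \cite{Krivelevich}.

\section{Groundwork}

All graphs are finite and simple. By a \emph{colored graph} we mean a complete
graph $K$ with a color $\overline{uv}$ on each edge $uv$. Sets of colors are
denoted by capital Greek letters. A \emph{clique} is a set of vertices of $K$,
with the coloring it inherits, and a \emph{monochrome} is a component of the
graph formed by the edges of one color. A subgraph is \emph{colorful} if no two
of its edges have the same color. In a rooted tree we picture the root at the
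top, so that the descendants of a vertex lie \emph{below} it. A \emph{leaf} is
a vertex with no children.

\begin{definition}
Let $s$ be a positive integer. A colored graph is \emph{$s$-sparse} if its
edges can be oriented so that each vertex is the tail of at most $s$ edges of
any one color.
\end{definition}

An $s$-sparse graph always comes with such an orientation, and we write
$u\to v$ when the edge $uv$ has tail $u$. Its cliques are again $s$-sparse. For
every vertex $u$ and every set $\Phi$ of colors,
\begin{equation}\label{Eq:Count}
 \left|\{v: u\to v,\ \overline{uv}\in\Phi\}\right|\le s|\Phi|.
\end{equation}

\begin{lemma}\label{Lem:Sparse}
If every nonempty monochromatic subgraph of $K$ has a vertex of degree at most
$s$, then $K$ is $s$-sparse. This is the case if $K$ has no monochromatic copy
of some tree on $s$ vertices.
\end{lemma}

\begin{proof}
Treat each color separately. Repeatedly delete a vertex of degree at most $s$,
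orienting its remaining edges away from it. For the second claim, a graph of
minimum degree greater than $s$ contains every tree on $s$ vertices.
\end{proof}

\begin{lemma}\label{Lem:Leaf}
Let $F$ be a colorful forest with fewer than $t$ vertices in an $s$-sparse
graph, and let $u$ be a vertex of $F$. Among any $2st$ vertices $v$ with
$u\to v$ there is one, outside $F$, such that $F+uv$ is colorful.
\end{lemma}

\begin{proof}
Fewer than $t$ of these vertices are in $F$, and by \eqref{Eq:Count} fewer than
$st$ are joined to $u$ in a color of $F$.
\end{proof}

\begin{definition}
A clique $I$ is \emph{lexical} with respect to an injective map $\mu$ from $I$
to the colors if $\overline{uv}=\mu(v)$ for all $u,v\in I$ with $u\to v$.
\end{definition}

If the orientation of a lexical clique is transitive, then each of its
triangles has exactly two colors. It is then an exact Gallai clique in the
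sense of \cite{BPV}, and has no colorful cycles. Nevertheless it is rich in
colorful trees, thanks to the following result of Havet and Thomass\'e
\cite{HT}.

\begin{theorem}\label{Thm:HT}
For $k\ge1$, every tournament on $2k$ vertices contains a copy of every rooted
tree on $k+1$ vertices, with all edges directed from parent to child.
\end{theorem}

\begin{corollary}\label{Cor:Lex}
A rooted forest with at most $k$ vertices can be embedded in any lexical clique
with at least $2k$ vertices in such a way that the edge from each vertex $v$ to
its parent, if it has one, has color $\mu(v)$.
\end{corollary}

\begin{proof}
Join the roots to a new common parent and apply Theorem \ref{Thm:HT}.
\end{proof}

\section{Links and knots}\label{Sec:Knots}

\emph{Throughout this section $T$ is a rooted tree with $t\ge 2$ vertices and
at most $t/1000$ leaves.}

Call a vertex of $T$ \emph{plain} if it is not the root and has exactly one
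child. The plain vertices induce a disjoint union of paths. Along each of these
paths, starting from the top, mark off as many consecutive blocks of $16$
vertices as possible. The first $15$ vertices of a block form a \emph{link},
and we name them $y_1,\dots,y_{15}$ from top to bottom. The components that
remain when all links are deleted from $T$ are the \emph{knots}.

No two links are adjacent. Thus every link has an \emph{upper knot}, containing
the parent of $y_1$, and a \emph{lower knot}, containing the child of $y_{15}$.
Every knot other than the one containing the root is the lower knot of exactly
one link.

\begin{lemma}\label{Lem:Knots}
The knots have at most $t/10$ vertices in all, and there are at least $3t/50$
links.
\end{lemma}

\begin{proof}
Suppose that there are $\lambda$ leaves and $m$ links. At most $\lambda-1$
vertices have two or more children, so at most $2\lambda$ vertices are not
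plain. Each maximal path of plain vertices is determined by the child of its
last vertex, which is not plain. Hence there are at most $2\lambda$ such paths,
and each has at most $15$ vertices outside the blocks. It follows that
$t-16m\le 32\lambda$, and so
\[
 t-15m\le 32\lambda+t/16\le t/10 .
\]
Both claims follow.
\end{proof}

Given a set $\mathcal Z$ of knots, we call a link an \emph{entrance} if its
upper knot is in $\mathcal Z$, and an \emph{exit} if its lower knot is in
$\mathcal Z$. A link may be both. The next result cuts $T$ into parts of
prescribed sizes, in such a way that the early parts have few exits.

\begin{proposition}\label{Pr:Cut}
Let $a_1,\dots,a_q\ge15$ be integers whose sum is at least $t$. Then there is a
set $\mathcal Z$ of knots, including the knot of the root, with the following
property. If $Z$ is the union of these knots, then the components of $T-Z$ can
be distributed among forests $F_1,\dots,F_q$, possibly empty, so that for each
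$i$
\begin{enumerate}
\item $F_i$ has at most $3a_i$ vertices, and
\item $F_1\cup\dots\cup F_i$ contains at most $i-1$ exits.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct subtrees $T=T_0\supseteq T_1\supseteq\cdots$. Each is a union of
knots and links and contains the parent of each of its nonroot vertices.
Suppose that $T_{i-1}$ is nonempty. The \emph{weight} of a knot $B$ of
$T_{i-1}$ is the number of vertices of $T_{i-1}$ in or below $B$. The
\emph{branches} at $B$ are the components of $T_{i-1}-B$ that lie below $B$.

If some knot has weight at least $a_i$, let $B_i$ be such a knot with no other
such knot below it. Otherwise let $B_i$ be the knot of the root. A branch at
$B_i$ consists of a link, possibly followed by a knot of weight less than $a_i$
together with everything below that knot. It therefore has fewer than
$a_i+15\le2a_i$ vertices.

If the branches at $B_i$ have at least $a_i$ vertices in all, let $D_i$ be a
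minimal union of branches having at least $a_i$ vertices, and put
$T_i=T_{i-1}-D_i$. If not, let $D_i$ be the union of all the branches at $B_i$,
and put $T_i=T_{i-1}-D_i-B_i$. In both cases $|D_i|\le3a_i$, and either $T_i$
is empty or at least $a_i$ vertices have been removed. So the process stops,
with $T_j$ empty, at some $j\le q$. The root lies in no $D_i$, whence it lies
in $B_j$.

Put $\mathcal Z=\{B_1,\dots,B_j\}$ and $F_i=D_i-Z$, with $F_i$ empty for $i>j$.
Every vertex outside $Z$ belongs to exactly one $D_i$. The parent of a vertex
of $D_i$ belongs to $D_i$ or to $B_i$, so each $F_i$ is a union of components
of $T-Z$. This gives (1). The link whose lower knot is $B_h$ lies in $T_{h-1}$
and is not removed at step $h$, so it can lie in $F_i$ only if $i>h$. This
gives (2).
\end{proof}

\section{Exceptional edges}\label{Sec:Exc}

We now turn to the colored graph. \emph{In this section and the next, $K$ is
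$s$-sparse, $t$ is a positive integer, and}
\[
 N=10^{10}st .
\]
We make no attempt to economize on constants.

\begin{definition}\label{Def:Layer}
A \emph{layering} of $K$ consists of disjoint cliques $R$, $L$ and $W$, with
$|L|=|W|=N$, such that
\begin{enumerate}
\item for each $r\in R$, at most $10^{-8}N$ vertices $\ell\in L$ satisfy
$\ell\to r$, and
\item for each $w\in W$, at most $2st$ vertices $\ell\in L$ satisfy $w\to\ell$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{Lem:Layer}
Suppose that $K$ has $n\ge10^{14}st$ vertices. Then either $K$ contains a
colorful copy of every tree on $t$ vertices, or $K$ has a layering with
$|R|\ge n-10^{11}st$.
\end{lemma}

\begin{proof}
If there is a nonempty clique within which every vertex is the tail of at least
$2st$ edges, then any tree on $t$ vertices can be grown in it by Lemma
\ref{Lem:Leaf}. Otherwise we can order the vertices of $K$, from last to first,
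so that each is the tail of fewer than $2st$ edges to earlier vertices. Let $W$
consist of the last $N$ vertices, $L$ of the $N$ before them, and $R_0$ of the
rest. Condition (2) holds. At most $2stN$ edges are directed from $L$ to $R_0$,
so condition (1) fails for at most $2\cdot10^8st$ vertices of $R_0$. Delete
them to obtain $R$.
\end{proof}

Fix a layering. A color which appears on more than $N/2$ of the edges between a
vertex $w\in W$ and $L$ is the \emph{majority color} of $w$, and is denoted by
$\mu(w)$. We write $W'$ for the set of vertices of $W$ which have a majority
color. An edge $v\to u$ within $W$ is \emph{exceptional} unless $u\in W'$ and
$\overline{vu}=\mu(u)$.

\begin{lemma}\label{Lem:Owners}
No color is the majority color of more than $4s$ vertices.
\end{lemma}

\begin{proof}
The clique $L\cup W$ has at most $2sN$ edges of any one color.
\end{proof}

An exceptional edge $v\to u$ differs in color from at least half of the edges
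between $u$ and $L$. We show next that this is essentially all that is needed
to make it the middle edge of a colorful path between two prescribed vertices
of $R$.

\begin{proposition}\label{Pr:Connect}
Suppose that there are at least $10^{-7}N^2$ exceptional edges. Let $r$ and
$r'$ be distinct vertices of $R$, let $X$ be a set of at most $t$ vertices, and
let $\Phi$ be a set of at most $t$ colors. Then there is a colorful path
$(r,\ell,v,u,\ell',r')$ which has no inner vertex in $X$ and no color in
$\Phi$.
\end{proposition}

\begin{proof}
Choose $\ell,\ell'\in L$ and $v,u\in W$ uniformly and independently. With
probability at least $5\cdot10^{-8}$,
\begin{equation}\tag{$\ast$}
 v\to u\ \text{ is an exceptional edge and }\ \overline{vu}\ne\overline{\ell'u}.
\end{equation}
We estimate the probability that something else goes wrong.

The probability that $\ell=\ell'$, or that one of the four vertices is in $X$,
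is at most $(4t+1)/N\le5st/N$. By Definition \ref{Def:Layer}, the probability
that one of
\[
 r\to\ell,\qquad r'\to\ell',\qquad \ell\to v,\qquad \ell'\to u
\]
fails is at most $2\cdot10^{-8}+4st/N$.

Now reveal $\ell,\ell',v,u$ in this order, and consider the five edges
\[
 r\ell,\qquad r'\ell',\qquad \ell v,\qquad \ell'u,\qquad vu .
\]
Call one of them \emph{spoiled} if it is directed as written and its color lies
in $\Phi$ or is the color of an earlier edge among the first three. For each of
the five, the tail and the at most $t+3$ forbidden colors are known before the
head is revealed. By \eqref{Eq:Count}, each is spoiled with probability at most
$s(t+3)/N\le4st/N$.

These probabilities add up to at most
$2\cdot10^{-8}+29\cdot10^{-10}<5\cdot10^{-8}$. So for some choice $(\ast)$
holds and none of the bad events occurs. The last two edges then differ in
color by $(\ast)$, and the path is as required.
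\end{proof}

\section{Lexical cliques}\label{Sec:Lex}

It remains to understand layerings with few exceptional edges. We shall find in
$W$ a sequence of lexical cliques, of total size proportional to $t$, in which
every vertex of the $i$th clique has enough exceptional edges to serve as the
last of $i-1$ exits. We have no control over the sizes of the individual
cliques, but Proposition \ref{Pr:Cut} requires almost none. The sets $\Gamma_h$
below will be the colors of six copies of the knots, one of which we must be
able to keep.

\begin{proposition}\label{Pr:Cliques}
Suppose that there are fewer than $10^{-7}N^2$ exceptional edges, and let
$\Gamma_1,\dots,\Gamma_6$ be pairwise disjoint sets of colors. Then there are
an index $h$, a partition of the colors outside $\Gamma_h$ into sets
$\Lambda_1$, $\Lambda_2$, $\Lambda_3$, and disjoint cliques
$I_1,\dots,I_q\subseteq W'$ with the following properties.
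\begin{enumerate}
\item The majority colors of the vertices of $I_1\cup\dots\cup I_q$ are
distinct and lie in $\Lambda_1$, and each $I_i$ is lexical with respect to
$\mu$.
\item $|I_i|\ge90$ for each $i$, and $\sum_i|I_i|\ge12t$.
\item Each $v\in I_i$ is the tail of at least $5s(i-1)$ edges $v\to u$ such
that $u\in W'$, $\mu(u)\in\Lambda_2$ and $\overline{vu}\in\Lambda_3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call an edge $v\to u$ within $W'$ \emph{free} if the colors $\mu(v)$, $\mu(u)$
and $\overline{vu}$ are all different, and let $d(v)$ be the number of free
edges with tail $v$. Free edges are exceptional, so fewer than $N/10$ vertices
have $d(v)>10^{-6}N$. All edges within $W\smallsetminus W'$ are exceptional, so
this set has at most $N/4$ vertices. Consequently
\[
 W''=\{v\in W': d(v)\le10^{-6}N\}
\]
has at least $N/2$ vertices.

We first divide the colors. Choose $h\in\{1,\dots,6\}$ uniformly at random, and
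put each color outside $\Gamma_h$ into one of $\Lambda_1$, $\Lambda_2$,
$\Lambda_3$, uniformly and independently. Call a free edge $v\to u$
\emph{usable} if
\[
 \mu(v)\in\Lambda_1,\qquad \mu(u)\in\Lambda_2,\qquad \overline{vu}\in\Lambda_3 .
\]
Three given colors all avoid $\Gamma_h$ with probability at least $1/2$, so
each free edge is usable with probability at least $1/54$. Call $v\in W''$
\emph{good} if $\mu(v)\in\Lambda_1$ and $v$ is the tail of at least $d(v)/108$
usable edges. If $d(v)>0$, the number of usable edges with tail $v$ is at most
$d(v)$ and has mean at least $d(v)/54$, so $v$ is good with probability at
least $1/108$. If $d(v)=0$, the probability is at least $5/18$. We may
therefore fix an outcome for which the set $U$ of good vertices satisfies
\[
 |U|\ge N/216 .
\]

Next we grade the good vertices. Define the \emph{rank} of $v\in U$ to be
\[
 \kappa(v)=1+\left\lfloor\frac{d(v)}{540s}\right\rfloor .
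\]
Then $\kappa(v)\le20t$, since $d(v)\le10^4st$. Moreover,
\begin{equation}\label{Eq:Usable}
 v\ \text{ is the tail of at least }\ 5s(\kappa(v)-1)\ \text{ usable edges.}
\end{equation}
Say that two vertices of $U$ \emph{conflict} if they have the same majority
color or are joined by an exceptional edge. A set without conflicts is lexical
with respect to $\mu$. If $v$ and $u$ conflict and $v\to u$, then the edge is
free, or $\overline{vu}=\mu(v)$, or $\mu(u)=\mu(v)$. By \eqref{Eq:Count} and
Lemma \ref{Lem:Owners},
\begin{equation}\label{Eq:Conflict}
 \left|\{u\in U: v\to u,\ u\text{ conflicts with }v\}\right|
 \le d(v)+5s\le545s\,\kappa(v).
\end{equation}
Thus the rank bounds both the help that a vertex offers and the harm that it
does.

Now we choose the cliques. For $i=1,2,\dots,20t$ in turn, let $U_i$ be the set
of those $v\in U$ with
\[
 i\le\kappa(v)<2i
\]
whose majority color is not that of any vertex of $I_1\cup\dots\cup I_{i-1}$.
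Let $I_i$ be a largest subset of $U_i$ without conflicts. Then (1) holds by
construction, and (3) holds by \eqref{Eq:Usable}. By \eqref{Eq:Conflict}, the
graph of conflicts on $U_i$ has average degree at most $2180si$, so Tur\'an's
theorem gives
\[
 |I_i|\ge\frac{|U_i|}{2200si}.
\]

Put $\sigma=\sum_i|I_i|$, and let $Y$ be the set of vertices of $U$ whose
majority color is not that of any vertex of any $I_i$. A vertex $v\in Y$ lies
in $U_i$ whenever $\kappa(v)/2<i\le\kappa(v)$. There are at least $\kappa(v)/2$
such $i$, so the sum of their reciprocals is at least $1/2$. Hence
\[
 \sigma\ \ge\ \sum_{v\in Y}\ \sum_{\kappa(v)/2<i\le\kappa(v)}\frac1{2200si}
 \ \ge\ \frac{|Y|}{4400s}.
\]
On the other hand $|U|\le|Y|+4s\sigma$ by Lemma \ref{Lem:Owners}. Therefore
\[
 \sigma\ge\frac{|U|}{4404s}\ge\frac{N}{10^6s}=10^4t .
\]

Finally, discard the cliques with fewer than $90$ vertices, and renumber the
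others in their original order. At most $1800t$ vertices are lost, so (2)
holds. Since no index has increased, (1) and (3) remain true.
\end{proof}

\section{Colorful trees}\label{Sec:Trees}

We can now assemble the pieces.

\begin{theorem}\label{Thm:Main}
An $s$-sparse colored graph with at least $10^{14}st$ vertices contains a
colorful copy of every forest with at most $t$ vertices.
\end{theorem}

\begin{proof}
We induct on $t$, the case $t=1$ being trivial. Every forest with at most $t$
vertices is contained in a tree with $t$ vertices, so it is enough to embed a
rooted tree $T$ with $t\ge2$ vertices. By Lemma \ref{Lem:Layer} we may assume
that there is a layering with $|R|\ge0.999\cdot10^{14}st$. By the induction
hypothesis,
\begin{equation}\label{Eq:Ind}
 \begin{gathered}
 R\text{ contains a colorful copy of every forest}\\
 \text{with at most }0.999t\text{ vertices.}
 \end{gathered}
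\end{equation}

Suppose first that $T$ has more than $t/1000$ leaves. Delete them, and embed
what remains in $R$ by \eqref{Eq:Ind}. Every vertex of $R$ is the tail of more
than $2st$ edges to $L$, so the leaves can be restored one at a time by Lemma
\ref{Lem:Leaf}. From now on we assume that $T$ has at most $t/1000$ leaves, so
that Section \ref{Sec:Knots} applies.

Suppose next that there are at least $10^{-7}N^2$ exceptional edges. Delete
$y_1,\dots,y_4$ from every link. By Lemma \ref{Lem:Knots} this removes at least
$0.24t$ vertices, and the remaining forest embeds in $R$ by \eqref{Eq:Ind}. For
each link in turn, use Proposition \ref{Pr:Connect} to join the images of $y_5$
and of the parent of $y_1$, avoiding all vertices and colors used so far. The
result is a colorful copy of $T$.

It remains to treat the case of fewer than $10^{-7}N^2$ exceptional edges. Let
$J$ be the forest formed by all the knots. By Lemma \ref{Lem:Knots} and
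\eqref{Eq:Ind}, $R$ contains a colorful forest consisting of six disjoint
copies $J_1,\dots,J_6$ of $J$. Their sets of colors $\Gamma_1,\dots,\Gamma_6$
are pairwise disjoint. Let $h$, $\Lambda_1$, $\Lambda_2$, $\Lambda_3$ and
$I_1,\dots,I_q$ be given by Proposition \ref{Pr:Cliques}. The integers
$a_i=\lfloor|I_i|/6\rfloor$ satisfy $a_i\ge15$ and $a_i\ge|I_i|/12$, so their
sum is at least $t$. Let $\mathcal Z$ and $F_1,\dots,F_q$ be given by
Proposition \ref{Pr:Cut}. We embed $T$ in four steps.

\emph{Step 1: the knots of $\mathcal Z$.} Map these to their copies in $J_h$.
Their edges receive distinct colors from $\Gamma_h$. The rest of $J_h$ is not
used.

\emph{Step 2: the bulk of the forests.} Obtain $F_i'$ from $F_i$ by deleting
the vertex $y_1$ of each entrance and the vertices $y_{14}$, $y_{15}$ of each
exit. The root of $T$ lies in a knot of $\mathcal Z$, so each component of
$F_i$ begins with an entrance. Hence $F_i'$ is a rooted forest whose roots are
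the vertices $y_2$ of the entrances in $F_i$. It has at most
$3a_i\le|I_i|/2$ vertices, and we embed it in $I_i$ by Corollary \ref{Cor:Lex}.
By Proposition \ref{Pr:Cliques}(1), the edges of all the $F_i'$ receive
distinct colors from $\Lambda_1$. The majority colors of the images of the
roots have not been used.

\emph{Step 3: the vertices $y_{14}$ of the exits.} Treat the exits in $F_1$,
then those in $F_2$, and so on. Consider an exit in $F_i$, and let $v\in I_i$
be the image of its vertex $y_{13}$. We map $y_{14}$ to a vertex $u\in W'$ with
$v\to u$, $\mu(u)\in\Lambda_2$ and $\overline{vu}\in\Lambda_3$, such that
neither $\mu(u)$ nor $\overline{vu}$ has arisen at an earlier exit. To see that
this is possible, note that at most $i-2$ exits have been treated before, by
Proposition \ref{Pr:Cut}(2). Each of them rules out at most $4s+s$ candidates,
by Lemma \ref{Lem:Owners} and \eqref{Eq:Count}. Proposition
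\ref{Pr:Cliques}(3) provides at least $5s(i-1)$ candidates, so one survives.
The vertex $u$ is new, because its majority color is.

\emph{Step 4: the remaining vertices.} These are the vertices $y_1$ of the
entrances and $y_{15}$ of the exits. Each has exactly two neighbors in $T$. One
of them has been mapped to a vertex $r\in R$. The other, which is $y_2$ or
$y_{14}$, has been mapped to a vertex $w\in W'$. The colors $\mu(w)$ arising in
this way are distinct, and none is the color of an edge embedded so far. We
reserve them all. Now take the remaining vertices one at a time, and map each
to an unused vertex $\ell\in L$ such that
\[
 \overline{\ell w}=\mu(w),\qquad r\to\ell,\qquad
 \overline{r\ell}\ \text{ is neither used nor reserved.}
\]
More than $N/2$ vertices of $L$ satisfy the first condition, and at most
$10^{-8}N$ violate the second. The used and reserved colors correspond to
distinct edges of $T$, so there are fewer than $t$ of them, and by
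\eqref{Eq:Count} the third condition excludes at most $st$ further vertices.
Fewer than $t$ vertices have been used. Since $10^{-8}N+st+t<N/2$, a suitable
$\ell$ exists.

We have mapped $T$ injectively into $K$ with distinct colors on all its edges.
\end{proof}

\section{Ramsey numbers}\label{Sec:Ramsey}

The following colorings show that Theorem \ref{Thm:Main} has the right order.
The use of affine planes for this purpose goes back to \cite{JJL}; we include
the argument for completeness.

\begin{lemma}\label{Lem:Plane}
For all integers $a\ge2$ and $k\ge4$ there is a colored graph with at least
$ak/8$ vertices and at most $k$ colors, in which every monochrome has at most
$a$ vertices.
\end{lemma}

\begin{proof}
Choose a prime $p$ with $k/4\le p\le k/2$. If $a\le p$, take as vertices the
$ap$ points of $\mathbb F_p^2$ on $a$ vertical lines. Color a nonvertical pair
by its slope. Color a vertical pair $(x,y),(x,y')$ by $y+y'$, using a second
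palette of $p$ colors. Every monochrome is contained in a nonvertical line or
has at most two vertices.

If $a>p$, replace each point of $\mathbb F_p^2$ by $\lfloor a/p\rfloor$
vertices, obtaining at least $ap/2$ in all. Color a pair coming from distinct
points by the direction of the line through them, and give all other pairs a
fixed one of these $p+1$ colors. Every monochrome comes from a single line, and
so has at most $a$ vertices.
\end{proof}

The upper bound in the next theorem is the conjecture of Jamison, Jiang and
Ling.

\begin{theorem}\label{Thm:JJL}
If $S$ and $T$ are trees with $s$ and $t$ vertices, then
\[
 f(S,T)\le10^{14}st .
\]
If $s\ge3$ and $t\ge6$, then also $f(S,T)>(s-1)(t-2)/8$.
\end{theorem}

\begin{proof}
The upper bound is Lemma \ref{Lem:Sparse} combined with Theorem
\ref{Thm:Main}. For the lower bound, take $a=s-1$ and $k=t-2$ in Lemma
\ref{Lem:Plane}.
\end{proof}

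Theorem \ref{Thm:Main} does not require the forbidden monochromatic graph to be
a tree. Write $\operatorname{ex}(n,S)$ for the largest number of edges in a
graph on $n$ vertices which has no copy of $S$.

\begin{corollary}\label{Cor:Bip}
Let $c\ge1$ and $0<\theta\le1$, and suppose that
$\operatorname{ex}(n,S)\le cn^{2-\theta}$ for all $n$. Then for every tree $T$
with $t$ vertices,
\[
 f(S,T)\le\left\lceil(2\cdot10^{14}ct)^{1/\theta}\right\rceil .
\]
In particular, $f(K_{a,b},T)=\Theta(t^a)$ for fixed $a\ge2$ and $b>(a-1)!$.
\end{corollary}

\begin{proof}
Let $n$ be the displayed bound. By Lemma \ref{Lem:Sparse}, a colored graph on
$n$ vertices with no monochromatic $S$ is $s$-sparse for
$s=\lfloor2cn^{1-\theta}\rfloor$. Since $n\ge10^{14}st$, Theorem
\ref{Thm:Main} applies.

For $S=K_{a,b}$ we may take $\theta=1/a$, by the theorem of K\H{o}v\'ari, S\'os
and Tur\'an \cite{KST}. Alon, R\'onyai and Szab\'o \cite{ARS} proved that, when
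$b>(a-1)!$, there are colorings with $k$ colors and $\Omega(k^a)$ vertices
which have no monochromatic $K_{a,b}$. For $k=t-2$ these contain no colorful
$T$.
\end{proof}

A copy of a graph is \emph{lexicographic} if its vertices can be ordered so
that two of its edges have the same color precisely when they have the same
first vertex. The \emph{Erd\H{o}s--Rado number} $ER(H)$, studied for sparse
graphs in \cite{GMSW}, is the least $n$ such that every colored graph on $n$
vertices contains a copy of $H$ which is monochromatic, colorful or
lexicographic.

\begin{corollary}
Every tree $T$ with $t$ vertices satisfies $ER(T)\le10^{14}t^2$. For trees of
bounded maximum degree, $ER(T)=\Theta(t^2)$.
\end{corollary}

\begin{proof}
We have $ER(T)\le f(T,T)$. In a colorful or lexicographic copy of $T$ the edges
of each color form a star. If $T$ has maximum degree $\Delta$, such a copy
therefore uses at least $(t-1)/\Delta$ colors. For $t$ large in terms of
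$\Delta$, apply Lemma \ref{Lem:Plane} with $a=t-1$ and
$k=\lceil(t-1)/\Delta\rceil-1$.
\end{proof}

The constant in Theorem \ref{Thm:JJL} is surely far from the truth.

\begin{problem}
Find the least constant $C$ such that $f(S,T)\le(C+o(1))st$ for all trees $S$
and $T$, as their numbers of vertices $s$ and $t$ tend to infinity.
\end{problem}

\end{document}
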